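\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{defn}{Definition}
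\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}

\title{The characteristic support of invariant right ideals in Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic analytic group, let $k$ be a field of characteristic $p$ and let $\Gamma$ be any group of automorphisms of $G$. We show that the least positive homological height of a $\Gamma$-invariant right ideal of $kG$ equals the least dimension of a non-zero Lie subalgebra of the Lie algebra of $G$ that is stable under the Lie algebra of $\Gamma$. This replaces a lower bound of Ardakov and Wadsley by the exact value, for every $p$ and every action. For uniform $G$, we deduce it from a description of every irreducible component of the characteristic support of every invariant subquotient of $kG$. We also prove the analogue of Roseblade's theorem conjectured by Ardakov and Wadsley, and show that it does not extend to right ideals when $G$ is non-abelian.
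\end{abstract}
\subjclass[2020]{16S34, 16P40, 22E20}
\maketitle

\section{Introduction}

\subsection{Invariant ideals in Iwasawa algebras}
Let $k$ be a field of characteristic $p$, and let $kG$ be the completed group algebra of a compact $p$-adic analytic group $G$; see \cite{AB} for background. When a group $\Gamma$ acts on $G$ by continuous automorphisms, one would like to know how large a $\Gamma$-invariant right ideal $I$ of $kG$ has to be. Size is measured by the \emph{homological height} of $I$, that is, the grade $j(kG/I)$. Two-sided ideals form the special case in which $G$ acts on itself by conjugation.

The general question was taken up by Ardakov and Wadsley \cite{AW}, building on work of Ardakov, Wei and Zhang \cite{AWZ1,AWZ2}. They assume that $p$ is odd, that $G$ and $\Gamma$ are uniform, and that $\Gamma$ acts trivially on $G/G^p$. They construct an $\Fp$-Lie algebra $\mathfrak a$ acting on $G/G^p$, and prove \cite[Theorem 4.8]{AW} that if $I$ is proper and non-zero, then at least one minimal prime above $\gr I$ contains $\mathfrak a\cdot v$ for some $v\neq0$. Hence
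\[j(kG/I)\geq u:=\min\{\dim \mathfrak a\cdot v : 0\neq v\in G/G^p\}.\]

More is known for special groups. For abelian $G$, Chai's rigidity theorem \cite{Chai} describes the invariant primes under reductive actions without trivial composition factors, and Ardakov \cite[Corollary 8.1]{A2} treats irreducible actions. Two-sided primes were classified by Ardakov \cite{A2} when $G$ is nilpotent and $p$-valued, and studied by Jones \cite{J} when $G$ is abelian-by-procyclic. The techniques of \cite{AW} have recently been applied to Gelfand--Kirillov dimension by Zhao \cite{Z}. For right ideals and general actions, we know of no earlier improvement of the bound $u$.

\subsection{Main results}\label{Results}
From now on $p$ is any prime. Let $\fg$ be the $\Qp$-Lie algebra of $G$, and let $\fs$ be the Lie algebra of the closure of the image of $\Gamma$ in $\GL(\fg)$. Thus $\fs$ acts on $\fg$ by derivations. If $\fg\neq0$, put
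\[\mu:=\min\{\dim\fn : \fn \text{ is a non-zero $\fs$-stable Lie subalgebra of }\fg\}.\]

\begin{MainThm}\label{ThmA}
Let $G$ be a compact $p$-adic analytic group of positive dimension, and let $\Gamma$ be any group of continuous automorphisms of $G$. Every proper $\Gamma$-invariant right ideal $I$ of $kG$ satisfies $j(kG/I)=0$ or $j(kG/I)\geq\mu$. The value $\mu$ is attained.
\end{MainThm}

If $G$ is uniform, then $j(kG/I)=0$ only for $I=0$. In this case we can say much more. Let $L\subset\fg$ be the Lie lattice of $G$, so that $\gr kG=\Sym(k\otimes L/pL)$. For a subspace $\mathfrak v$ of $\fg$, write $\ov{\mathfrak v}$ for the image of $\mathfrak v\cap L$ in $L/pL$. It has the same dimension as $\mathfrak v$.

\begin{defn}
An \emph{$\fs$-pair} $(\fn,\fc)$ consists of a Lie subalgebra $\fc$ of $\fg$ and an ideal $\fn$ of $\fc$ such that $\fs\cdot\fc\subseteq\fn$. A graded prime $P$ of $\gr kG$ is \emph{of type $(\fn,\fc)$} if $P$ contains $\ov\fn$ and is generated by $P\cap\Sym(k\otimes\ov\fc)$.
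\end{defn}

Such a prime lies between the ideals generated by $\ov\fn$ and $\ov\fc$, so
\begin{equation}\label{Heights}
\dim\fn\leq\hgt P\leq\dim\fc.
\end{equation}

\begin{MainThm}\label{ThmB}
Let $G$ be uniform, and let $\Gamma$ be any group of automorphisms of $G$.
\begin{enumerate}[{(}a{)}]
\item If $I\subseteq J$ are $\Gamma$-invariant right ideals of $kG$, then every minimal prime in the characteristic support $\Ch(J/I)$ is of type $(\fn,\fc)$ for some $\fs$-pair $(\fn,\fc)$.
\item Conversely, let $P$ be of type $(\fn,\fc)$, with $\fc/\fn$ abelian. Then $P$ is a minimal prime above $\gr I$ for some $\Gamma$-invariant right ideal $I$ with $j(kG/I)=\hgt P$.
\end{enumerate}
\end{MainThm}

The algebra $\mathfrak a$ maps $\ov\fc$ into $\ov\fn$. So part (a) shows in particular that the conclusion of \cite[Theorem 4.8]{AW} holds for \emph{every} minimal prime above $\gr I$. For many actions the two parts together list all possible components and all possible heights; see \S\ref{Lists}. We do not decide which primes of type $(\fn,\fc)$ occur when $\fc/\fn$ is non-abelian. For trivial $\Gamma$, that would amount to finding the components of the supports of arbitrary $kG$-modules.

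\subsection{Consequences}\label{Table}
In the setting of \cite{AW}, the number $u$ is at most the dimension of any non-zero $\fs$-submodule of $\fg$. The true bound $\mu$ also depends on the Lie bracket. Here are some examples, in which $\fg$ is split and $\Gamma$ is a subgroup acting by conjugation.
\[\begin{array}{c|cccc}
\fg&\mathfrak{sl}_n&\mathfrak{so}_{n+1}\ (n\geq5)&F_4&E_6\\
\fs&\mathfrak{sl}_n&\mathfrak{so}_n&B_4&F_4\\ \hline
u&\leq 2n-2&\leq n&\leq16&\leq26\\
\mu&n^2-1&n(n-1)/2&36&52
\end{array}\]
The first column concerns two-sided ideals. More generally, Theorem \ref{ThmA} shows that if $G$ is uniform and $\fg$ is simple, then non-zero two-sided ideals have finite codimension, a question raised in \cite[\S6]{AB}. In \S\ref{Linear} we prove the conjecture of \cite[\S5.1]{AW}, and in \S\ref{Perm} we decide when a permutation module is just infinite.

\subsection{The method}
As in \cite{AWZ1,AWZ2,AW}, we expand $\gamma^{p^n}$ to first order, for $\gamma\in\Gamma$, and separate the terms using a Moore determinant. From \cite{A2} we take the idea that stability under a single operator of multiplication by a function already gives control by a proper subgroup.

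There are two further ingredients. First, we filter by the augmentation ideal of a normal subgroup built from the action, and use the Artin--Rees property in place of microlocalisation. Second, we do not try to control the ideal itself, which is impossible in general (Example \ref{Linear}). Instead we show that $J/I$ contains modules induced from smaller and smaller open subgroups. These subgroups shrink to a closed subgroup, whose Lie algebra is $\fc$.

\subsection{An outline of the paper}
Section \ref{Prelim} concerns induced modules. Section \ref{ControlSec} proves a control theorem modulo modules with small support. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section \ref{MainSec}, and Section \ref{Appl} contains the applications.

\section{Characteristic support and induction}\label{Prelim}

\subsection{Uniform groups}\label{Unif}
Until \S\ref{PfA}, $G$ is uniform of dimension $d$, with Lie lattice $L$, and $G_n:=\exp(p^nL)$. Modules are finitely generated right modules, and $\Ind_U^GF:=F\otimes_{kU}kG$. For a closed subgroup $U$ of $G$, the algebra $kU$ is noetherian and local, with maximal ideal $\fm_U$. It is complete, and its right ideals are closed.

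We use the following facts from \cite[Chapters 4, 7 and 9]{DDMS} and \cite[\S6]{AWZ1}. The $\fm_G$-adic graded ring is $B=\Sym(k\otimes L/pL)$, where $y+pL$ is the class of $\exp(y)-1$ in $\fm_G/\fm_G^2$. Let $y_1,\ldots,y_d$ be a basis of $L$ and put $g_i=\exp(y_i)$. Then $\lambda\mapsto g_1^{\lambda_1}\cdots g_d^{\lambda_d}$ induces bijections $(\mathbb Z/p^n)^d\to G/G_n$, and the elements of $kG$ are the ordered power series in the $g_i-1$. We have $\fm_{G_n}\subseteq\fm_G^{p^n}$. If $\fc$ is a Lie subalgebra of $\fg$, then $\exp(\fc\cap L)$ is a uniform subgroup.

\subsection{The characteristic support}\label{Supp}
For a $kG$-module $M$ with a good filtration, $\Ch(M)$ is the set of graded primes of $B$ that contain the annihilator of $\gr M$. For a graded prime $P$, the length $\ell_P(M)\in\mathbb N\cup\{\infty\}$ of $(\gr M)_P$ is independent of the filtration and additive in exact sequences. It is non-zero exactly when $P\in\Ch(M)$, and it is finite when $P$ is minimal in $\Ch(M)$.

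Let $\dim M$ be the Krull dimension of $\gr M$. For $M\neq0$,
\[j(M)=d-\dim M=\min\{\hgt P:P\in\Ch(M)\}.\]
Grade and dimension are unchanged by restriction to, and induction from, open subgroups; in particular they make sense over any compact $p$-adic analytic group. See \cite[\S5]{AB} and \cite[\S2]{AW}. A module is \emph{pure} if all its non-zero submodules have the same dimension.

\subsection{Modules induced from small open subgroups}\label{Induced}
\begin{lem}
Let $\fc$ be a Lie subalgebra of $\fg$, let $C=\exp(\fc\cap L)$, and let $P$ be minimal in $\Ch(M)$. Suppose that for infinitely many $n$, the module $M$ has a submodule $Y$ that is induced from $CG_n$ and satisfies $P\in\Ch(Y)$. Then $P$ is generated by $P\cap\Sym(k\otimes\ov\fc)$.
\end{lem}
\begin{proof}
Choose the basis of $L$ so that $y_1,\ldots,y_e$ is a basis of $\fc\cap L$, and write $B=k[X_1,\ldots,X_d]$ accordingly. The group $CG_n$ consists of the products $g_1^{\lambda_1}\cdots g_d^{\lambda_d}$ with $p^n\mid\lambda_i$ for $i>e$. So for the subspace filtration,
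\[\gr k[CG_n]=B_n:=k[X_1,\ldots,X_e,X_{e+1}^{p^n},\ldots,X_d^{p^n}].\]
As $B$ is free over $B_n$, the algebra $kG$ is filtered free over $k[CG_n]$. Hence if $Y=\Ind_{CG_n}^GY_0$, then $\gr Y=\gr Y_0\otimes_{B_n}B$ for suitable good filtrations.

Put $P_n=P\cap B_n$. Since $P\in\Ch(Y)$, the module $(\gr Y_0)_{P_n}$ is non-zero, so it maps onto the residue field of $P_n$. Therefore $(\gr Y)_P$ maps onto $B_P/P_nB_P$, and the latter has length at most $\ell_P(M)$. It follows that the descending chain of ideals $Q_n:=B\cap P_nB_P$ stabilises at a $P$-primary ideal $Q$.

Every $p^n$-th power in $B$ lies in $B_n$, so
\[Q_n=\{f\in B: hf\in P_nB\text{ for some }h\in B_n\setminus P_n\}.\]
Thus $Q_n$ is stable under all $B_n$-linear endomorphisms of $B$. These include the divided power derivatives of order less than $p^n$ in $X_{e+1},\ldots,X_d$. So $Q$ is stable under the divided power derivatives of all orders in these variables. By descending induction on degree, $Q$ contains the coefficients in $k[X_1,\ldots,X_e]$ of each of its elements. Hence $Q$ is extended from $k[X_1,\ldots,X_e]$, and so is its radical $P$.
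\end{proof}

\subsection{Orbital subquotients}\label{Orbital}
Because right ideals are closed, we may and do assume that $\Gamma$ is a closed subgroup of $\Aut(G)\subseteq\GL(L)$. Any given finite collection of cosets of open subgroups of $G$ is fixed by an open subgroup of $\Gamma$.

Let $K\leq U$ be open subgroups of $G$. We call a right $kK$-submodule of $kU$ \emph{orbital} if it is stable under an open subgroup of $\Gamma$. If $I\subseteq J$ are orbital, we call $J/I$ an \emph{orbital $kK$-subquotient} of $kU$; when $K=U$ we omit the prefix $kK$. A submodule of $J/I$ is orbital if its preimage in $J$ is.

Finite sums and intersections of orbital submodules are orbital. So is a translate $Jg$ with $g\in U$, regarded as a module over $k[g^{-1}Kg]$, because $\gamma(g)\in Kg$ for all $\gamma$ close to $1$.

\begin{lem}
Let $E'$ be a non-zero orbital $kK$-subquotient of $kU$. Then there are $g\in U$ and a non-zero orbital subquotient $E''$ of $k[gKg^{-1}]$ such that $\Ind_{gKg^{-1}}^UE''$ embeds in $\Ind_K^UE'$.
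\end{lem}
\begin{proof}
Write $E'=J/I$ and $kU=\bigoplus_i h_ikK$ with $h_i\in U$. Put $Z_i=\bigoplus_{j\leq i}h_jkK$, let $i$ be least such that $J\cap Z_i\neq I\cap Z_i$, and put $g=h_i$. Projection onto $gkK$ identifies the non-zero submodule $(J\cap Z_i)/(I\cap Z_i)$ of $E'$ with $J''/I''$, for orbital submodules $I''\subseteq J''$ of $gkK$. Take $E''=J''g^{-1}/I''g^{-1}$. Conjugate modules have isomorphic inductions, so the lemma follows.
\end{proof}

\section{A control theorem for orbital submodules}\label{ControlSec}

\subsection{Support along a normal subgroup}\label{Sigma}
Let $K$ be an open subgroup of $G$, and let $D$ be a uniform closed normal subgroup of $K$ such that $K$ acts trivially on $V:=D/D^p$. Put $A=kK$ and $\omega=(D-1)A$. In \S\ref{Sigma} and \S\ref{Moore}, the symbol $\gr$ refers to $\omega$-adic filtrations.

Choose $u_1,\ldots,u_r\in D$ lifting a basis $X_1,\ldots,X_r$ of $V$, and put $b_j=u_j-1$. We let $V$ act on graded modules through the linear map $V\to\omega/\omega^2$ that sends $X_j$ to the class of $b_j$. The $b_j$ generate $\omega$. They commute with $K$ modulo $\omega^2$, and with each other modulo $\omega^3$. So $\gr A$ is a quotient of the polynomial ring $(A/\omega)[X_1,\ldots,X_r]$ in central variables, and is noetherian.

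The ideals $\omega^n\subseteq\fm_K^n$ are closed, so the $\omega$-adic filtration is complete. A complete filtered ring with noetherian graded ring has a noetherian Rees ring \cite[Chapter II, Proposition 2.2.1]{LV}. Thus
\[\wt A:=\bigoplus_{n\in\mathbb Z}\omega^nT^n\subseteq A[T,T^{-1}]\]
is noetherian; here $\omega^n=A$ for $n\leq0$. An $A$-module $M$ gives an $\wt A$-module $\wt M=\bigoplus_n M\omega^nT^n$, and $N\subseteq M$ implies $\wt N\subseteq\wt M$.

Let $W$ be a proper subspace of $V$, and choose the basis so that $W$ is spanned by $X_{s+1},\ldots,X_r$. Let $\fj$ be the ideal of $\wt A$ generated by $T^{-1},b_{s+1}T,\ldots,b_rT$. Then
\[\wt M/\wt M\fj=M(W):=\gr M/(\gr M)W.\]
Each generator of $\fj$ is central modulo its predecessors. In a noetherian ring such an ideal has the Artin--Rees property \cite[4.2.2 and 4.2.7]{MR}. So for $N\subseteq M$ we have
\begin{equation}\label{AR}
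\wt N\cap\wt M\fj^n\subseteq\wt N\fj\quad\text{for all }n\gg0.
\end{equation}

\begin{defn}
Let $\sigma(M)$ be the set of proper subspaces $W$ of $V$ such that $M(W)$ is not killed by any product of elements of $V\setminus W$.
\end{defn}

\begin{lem}
\begin{enumerate}[{(}a{)}]
\item We have $\sigma(M\oplus M')=\sigma(M)\cup\sigma(M')$. If $N$ is a subquotient of $M$, then $\sigma(N)\subseteq\sigma(M)$.
\item Let $V'$ be a subspace of $V$ that is contained in no member of $\sigma(M)$. Then $\gr M/(\gr M)V'$ is zero in all large degrees.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Direct sums and quotients are clear. Let $N\subseteq M$, and suppose that a product $\theta$ of elements of $V\setminus W$ kills $M(W)$. By \eqref{AR}, $N(W)$ is a subquotient of $\wt M/\wt M\fj^n$ for some $n$. Filter the latter module by powers of the central element $T^{-1}$, and then filter each factor using the monomials in the central elements $X_{s+1},\ldots,X_r$. This gives a finite filtration whose factors are quotients of $M(W)$. Hence a power of $\theta$ kills $N(W)$.

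(b) We show by descending induction on $W\supseteq V'$ that $M(W)=\gr M/(\gr M)W$ vanishes in large degrees. For $W=V$ it is concentrated in degree zero. Otherwise it is killed by a product $v_1\cdots v_t$ with $v_i\in V\setminus W$. Each module $M(W)v_1\cdots v_{i-1}/M(W)v_1\cdots v_i$ is a shifted quotient of $M(W+\Fp v_i)$, to which the inductive hypothesis applies.
\end{proof}

\subsection{Separating Frobenius powers}\label{Moore}
Keep the notation above, with $W$ spanned by $X_{s+1},\ldots,X_r$.

\begin{prop}
Suppose that $v_1,\ldots,v_r\in M$ satisfy
\[\sum_{j=1}^rv_jb_j^{p^n}\in M\omega^{2p^n}\quad\text{for all }n\gg0,\]
and let $N=v_1A+\cdots+v_sA$. Then $W\notin\sigma(N)$.
\end{prop}
\begin{proof}
We have $M\omega^{2p^n}T^{p^n}\subseteq\wt MT^{-p^n}\subseteq\wt M\fj^{p^n}$. Also $v_j(b_jT)^{p^n}\in\wt M\fj^{p^n}$ for $j>s$. So the hypothesis and \eqref{AR} give
\[\sum_{j\leq s}v_j(b_jT)^{p^n}\in\wt N\cap\wt M\fj^{p^n}\subseteq\wt N\fj\quad\text{for all }n\gg0.\]
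In other words, the generators $\ov v_1,\ldots,\ov v_s$ of $N(W)$ satisfy $\sum_{j\leq s}\ov v_jX_j^{p^n}=0$ for all large $n$.

Take $s$ consecutive values of $n$ and apply Cramer's rule. We find that $\Delta^{p^n}$ kills every $\ov v_j$, where $\Delta=\det(X_j^{p^{i-1}})_{1\leq i,j\leq s}$. By Moore's identity, $\Delta$ is a product of non-zero $\Fp$-linear combinations of $X_1,\ldots,X_s$. These are central and lie in $V\setminus W$.
\end{proof}

\subsection{The cocycle of the action}\label{Cocycle}
The group $G\rtimes\Gamma$ has Lie algebra $\fg\rtimes\fs$. Write $x^g=\Ad(g^{-1})x$. Fix a basis $x_1,\ldots,x_m$ of $\fs$, and define analytic maps $\xi_i:G\to\fg$ by
\[\xi_i(g)=x_i^g-x_i,\qquad\text{so that}\qquad\xi_i(gh)=\xi_i(g)^h+\xi_i(h).\]
The map $\xi_i$ vanishes at $1$, and its derivative there is $y\mapsto x_i\cdot y$. After multiplying the $x_i$ by a power of $p$, we may assume that $\gamma_i:=\exp(x_i)$ lies in $\Gamma$ and that $\xi_i(G_n)\subseteq p^nL$ for all $n\geq0$.

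For a closed subgroup $C$ of $G$ with Lie algebra $\fc$, let $\Lambda(C)\subseteq L$ be the $\Zp$-span of the sets $\xi_i(C)$. The cocycle identity shows that it is $C$-stable. Differentiating gives
\begin{equation}\label{Lie}
\fs\cdot\fc\subseteq\Qp\Lambda(C)\qquad\text{and}\qquad[\fc,\Qp\Lambda(C)]\subseteq\Qp\Lambda(C).
\end{equation}

Now fix an \emph{open} subgroup $U$ of $G$. Put $\Lambda=\Lambda(U)$ and $V=\Lambda/p\Lambda$. By \eqref{Lie}, $\Qp\Lambda$ is an ideal of $\fg\rtimes\fs$. The reductions $\ov\xi_i:U\to V$ form a cocycle $\ov\xi:U\to V^m$, which defines an affine right action of $U$ on $V^m$:
\[w\cdot h=w^h+\ov\xi(h).\]
Let $K$ be the kernel of this action. It is open and normal in $U$, it acts trivially on $V$, and $\ov\xi$ is constant on its cosets.

Choose $c$ so large that $G_c\leq K$ and $p^c\Lambda$ is a powerful Lie lattice. Then $D:=\exp(p^c\Lambda)$ is a uniform normal subgroup of $U$ contained in $K$. We identify $D/D^p$ with $V$, so that \S\ref{Sigma} applies. If $F$ is a $kK$-submodule of a $kU$-module, then $\sigma(Fg)=\sigma(F)^g$ for $g\in U$.

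Some open subgroup of $\Gamma$ stabilises $D$ and every coset of $K$ in $U$, and acts trivially on $V$. Twisting a $kK$-module by an element of this subgroup does not change $\sigma$.

\subsection{The control theorem}\label{Control}
A function $\phi:U/K\to\Fp$ defines a $kK$-linear operator on $kU$, namely multiplication by $\phi(g)$ on the summand $gkK$. These operators commute with each other and with an open subgroup of $\Gamma$, and they satisfy $\phi^p=\phi$.

\begin{thm}
Let $I$ be an orbital $kK$-submodule of $kU$, and let $W$ be a proper subspace of $V$. Let $\phi=f\circ\ov\xi_i$, where $f\in V^\ast$ vanishes on $W$. Then
\[W\notin\sigma\big((\phi I+I)/I\big).\]
In particular, if $W\in\sigma(F)$ for every non-zero $kK$-submodule $F$ of $kU/I$, then $\phi I\subseteq I$.
\end{thm}
\begin{proof}
Drop the index $i$. Choose the basis of $V$ as in \S\ref{Moore}, and write $\ov\xi(g)=\sum_j\phi_j(g)X_j$. For small $t\in\Zp$ and $g\in U$, we have in $G\rtimes\Gamma$
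\[g^{-1}\gamma^t(g)=\exp(tx^g)\exp(-tx).\]
By the Campbell--Hausdorff formula, the logarithm of this element is $t\xi(g)+O(t^2)$, uniformly in $g$. This logarithm lies in $\Qp\Lambda$, because $x^g$ and $x$ agree modulo that ideal. So for all large $n$ and all $g\in U$,
\[g^{-1}\gamma^{p^{n+c}}(g)\in\exp\big(p^{n+c}\xi(g)+p^{n+c+1}\Lambda\big)\subseteq D^{p^n}.\]
Modulo $\fm_{D^{p^n}}^2\subseteq\omega^{2p^n}$, this element is congruent to $1+\sum_j\phi_j(g)b_j^{p^n}$. Multiply by $g$ on the left, and use linearity and continuity:
\[\gamma^{p^{n+c}}(z)\equiv z+\sum_j(\phi_jz)\,b_j^{p^n}\pmod{kU\omega^{2p^n}}\qquad\text{for all }z\in kU.\]

If $z\in I$, then the left-hand side lies in $I$ for large $n$. So Proposition \ref{Moore} applies to the elements $v_j=\phi_jz+I$ of $kU/I$. As $\phi$ is a linear combination of $\phi_1,\ldots,\phi_s$, Lemma \ref{Sigma}(a) shows that $W\notin\sigma((\phi z+I)kK)$. Now let $z$ run through a finite set of generators of $I$, and apply that lemma again.
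\end{proof}

\section{Invariant subquotients of Iwasawa algebras}\label{MainSec}

\subsection{A dichotomy}\label{Dich}
The next result says that either the values of the cocycle act by small operators on part of a module, or part of the module is induced from a proper subgroup.

\begin{prop}
Let $U$ be an open subgroup of $G$, let $E$ be a non-zero orbital subquotient of $kU$, and let $l\geq0$. Then at least one of the following holds.
\begin{enumerate}[{(}i{)}]
\item There are a non-zero submodule $F$ of $E$ and integers $a,c\geq0$, with $G_c\leq U$, such that
\[F\big(\exp(p^cy)-1\big)^{a+t}\subseteq F\fm_{G_{c+l}}^t\quad\text{for all }y\in\Lambda(U)\text{ and }t\geq0.\]
\item There are a proper subgroup $U'$ of $U$ containing $U\cap G_l$, and a non-zero orbital subquotient $E'$ of $kU'$, such that $\Ind_{U'}^UE'$ embeds in $E$.
\end{enumerate}
\end{prop}
\begin{proof}
Use the notation of \S\ref{Cocycle}. Let $V'$ be the image of $\Lambda\cap p^lL$ in $V$; this subspace is $U$-stable. If $h\in U\cap G_l$, then $\xi_i(h)$ and $y^h-y$ lie in $\Lambda\cap p^lL$ for all $y\in\Lambda$. So $U\cap G_l$ acts trivially on $V/V'$, and its affine action on $(V/V')^m$ is trivial too.

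\emph{Step 1: primary submodules.} For a $kK$-module $F$, put
\[\tau(F)=\{W\in\sigma(F):W\supseteq V'\}.\]
Say that $F$ is \emph{$\Sigma$-primary} if $\tau(F')=\Sigma$ for all non-zero submodules $F'$ of $F$.

A sum of submodules that are primary for distinct sets $\Sigma$ is direct. This follows by induction on the number of terms, since a non-zero submodule of a direct sum has a non-zero submodule that embeds in one of the summands.

Let $M$ be a non-zero orbital $kK$-subquotient of $kU$, and let $\Sigma$ be minimal among the sets $\tau(F)$ with $0\neq F\subseteq M$. Let $M[\Sigma]$ be the sum of all $kK$-submodules $F$ with $\tau(F)\subseteq\Sigma$. By Lemma \ref{Sigma}(a) it is non-zero and $\Sigma$-primary. By the last paragraph of \S\ref{Cocycle} it is orbital.

Fix such a minimal set $\Sigma$ for $M=E$, and let $U_\Sigma$ be its stabiliser in $U$. Then $U_\Sigma$ contains $K$ and $U\cap G_l$. Since $E[\Sigma]g=E[\Sigma^g]$, the module $E[\Sigma]$ is $U_\Sigma$-stable, and
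\begin{equation}\label{FirstInd}
\Ind_{U_\Sigma}^UE[\Sigma]\hookrightarrow E.
\end{equation}

\emph{Step 2: the case $\Sigma=\emptyset$.} Here $F:=E[\emptyset]$ is a $kU$-submodule. Let $\omega'$ be the ideal of $kK$ generated by $D'-1$, where $D'=D\cap G_{c+l}$. The image of $D'$ in $V$ is $V'$. So by Lemma \ref{Sigma}(b) there is an $a$ such that
\[F\omega^{j+1}=F\omega^j\omega'+F\omega^{j+2}\quad\text{for all }j\geq a.\]
Nakayama's Lemma removes the last term. Hence $F\omega^{a+t}\subseteq F(\omega')^t\subseteq F\fm_{G_{c+l}}^t$, which gives (i).

From now on we assume that $\Sigma\neq\emptyset$, and we prove (ii).

\emph{Step 3: enlarging the denominator.} Write $E=J/I$ and $E[\Sigma]=J_1/I$. Choose an orbital $kU_\Sigma$-submodule $I_1$ of $kU$ that is maximal subject to $I_1\cap J_1=I$. Put $M=kU/I_1$, and let $E_1\cong E[\Sigma]$ be the image of $J_1$ in $M$. By maximality, every non-zero orbital $kU_\Sigma$-submodule of $M$ meets $E_1$.

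We claim that $\tau(F)\supseteq\Sigma$ for every non-zero $kK$-submodule $F$ of $M$. If not, then some set $\Sigma'$ that is minimal for $M$ differs from $\Sigma$. For $h\in U_\Sigma$, the module $M[\Sigma']h$ is primary for $(\Sigma')^h\neq\Sigma$. By Step 1, the sum of these modules meets $E_1$ trivially. This sum is a non-zero orbital $kU_\Sigma$-submodule, so we have a contradiction.

Let $\Phi$ be the finite set of functions $f\circ\ov\xi_i$ such that $f$ vanishes on some member of $\Sigma$. By the claim and Theorem \ref{Control}, each $\phi\in\Phi$ preserves $I_1$, and so acts on $M$. Let $V_0$ be the intersection of the members of $\Sigma$. Then $V'\subseteq V_0\neq V$, and $V_0$ is $U_\Sigma$-stable. The decomposition of $M$ into simultaneous eigenspaces for $\Phi$ is
\[M=\bigoplus_{w\in(V/V_0)^m}M_w,\]
where $M_w$ is the image of the sum of those $gkK$ for which $\ov\xi(g)$ reduces to $w$. The cocycle identity gives $M_wh=M_{w\cdot h}$ for $h\in U_\Sigma$.

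\emph{Step 4: $E_1$ meets some $M_w$.} Let $F$ be a non-zero orbital $kK$-submodule of $E_1$. Let $\phi\in\Phi$, associated with $W\in\Sigma$. Define orbital $kK$-submodules
\[F_j=\{v\in F:\phi v,\ldots,\phi^jv\in F\},\qquad F_0=F.\]
Then $F_{j+1}$ is the kernel of the surjection $\phi:F_j\to(\phi F_j+F_j)/F_j$. Apply Theorem \ref{Control} to the preimage of $F_j$ in $kU$: it shows that $W$ does not lie in $\sigma$ of the target. On the other hand, if $F_j\neq0$ then $W\in\sigma(F_j)$, because $E_1$ is $\Sigma$-primary. So $F_j\neq0$ implies $F_{j+1}\neq0$.

Thus $F_{p-1}\neq0$. It is $\phi$-stable, since $\phi^p=\phi$. Therefore $F$ contains a non-zero orbital $kK$-submodule on which $\phi$ acts as a scalar. Repeating this for each $\phi\in\Phi$, we find $w$ such that $E':=E_1\cap M_w\neq0$.

\emph{Step 5: conclusion.} Let $U'$ be the stabiliser of $w$ in $U_\Sigma$. It contains $U\cap G_l$, and $E'$ is an orbital $kU'$-subquotient of $kU$. The translates of $E'$ by distinct cosets of $U'$ in $U_\Sigma$ lie in distinct summands of $M$. So $\Ind_{U'}^{U_\Sigma}E'$ embeds in $E_1$, and by \eqref{FirstInd}, $\Ind_{U'}^UE'$ embeds in $E$.

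Suppose that $U'=U$. Since $M_w\neq0$, the point $w$ lies in the $U$-orbit of $0$ in $(V/V_0)^m$. So $U$ fixes $0$, which means that all values of the $\ov\xi_i$ lie in $V_0$. These values span $V$, a contradiction. Hence $U'\neq U$.

Finally apply Lemma \ref{Orbital}. This replaces $U'$ by a conjugate in $U$, which still contains the normal subgroup $U\cap G_l$, and gives (ii).
\end{proof}

\subsection{Passing to the limit}\label{Limit}
\begin{lem}
Let $E$ be a non-zero orbital subquotient of $kG$. There is a closed subgroup $C$ of $G$ with the following property. For each $l\geq0$ and all sufficiently large $n$, there is a non-zero $k[CG_n]$-module $F$ such that $\Ind_{CG_n}^GF$ embeds in $E$ and $F$ satisfies the condition in Proposition \ref{Dich}(i), with $U=CG_n$.
\end{lem}
\begin{proof}
Let $\mathcal U$ be the set of open subgroups $U$ for which $kU$ has a non-zero orbital subquotient $E_U$ such that $\Ind_U^GE_U$ embeds in $E$. It contains $G$. It is closed under passing to larger subgroups, because induction takes orbital subquotients to orbital subquotients.

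Consider the closed subgroups $C$ such that $CG_n\in\mathcal U$ for all $n$. An open subgroup that contains the intersection of a chain of closed subgroups contains a member of the chain, by compactness. So by Zorn's Lemma there is a minimal such $C$.

Fix $l$, and apply Proposition \ref{Dich} to $E_{CG_n}$ for each $n\geq l$. It is enough to show that (ii) holds for only finitely many $n$. Whenever (ii) holds, we obtain $U'\in\mathcal U$ with
\[CG_n\cap G_l\leq U'<CG_n.\]
Then $U'\supseteq G_n$, so $U'=C'G_n$, where $C'=U'\cap C$ is a proper subgroup of $C$ containing $C\cap G_l$. There are only finitely many such subgroups $C'$. If one of them occurred for infinitely many $n$, then $C'G_n$ would lie in $\mathcal U$ for all $n$, contradicting the minimality of $C$.
\end{proof}

\subsection{The pair attached to a pure module}\label{Pair}
We do not yet know that the Lie algebra of $C$ is $\fs$-stable. To prove this, we measure supports over all open uniform subgroups $H$ of $G$. We write $\Ch_H$ for the characteristic support over $kH$, and $\ov{\mathfrak v}_H$ for the reduction of a subspace $\mathfrak v$ with respect to the Lie lattice $L_H$.

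\begin{thm}
Let $E$ be a non-zero pure orbital subquotient of $kG$, of dimension $\delta$. There is an $\fs$-pair $(\fn,\fc)$ with the following properties.
\begin{enumerate}[{(}a{)}]
\item For each open uniform subgroup $H$ of $G$, some prime of height $d-\delta$ in $\Ch_H(E)$ is of type $(\fn,\fc)$.
\item If $P$ is minimal in $\Ch(E)$ and lies in the support of every non-zero submodule of $E$, then $P$ is of type $(\fn,\fc)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $C$ be as in Lemma \ref{Limit}, let $\fc$ be its Lie algebra, and put $\fn=\Qp\Lambda(C)$. Given $H$, choose $b,e\geq0$ such that
\[p^bL\subseteq L_H\qquad\text{and}\qquad p^e(\fn\cap L_H)\subseteq\Lambda(C).\]
Put $l=b+e+1$. For large $n\geq b$, let $U=CG_n$, take $F$, $a$ and $c$ from the lemma, and define
\[Y_n=\Ind_{U\cap H}^HF.\]
This is a $kH$-submodule of $\Ind_U^GF$, and hence of $E$. Since $E$ is pure,
\[\dim Y_n=\dim F=\dim\Ind_U^GF=\delta.\]

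We first show that every prime in $\Ch_H(Y_n)$ contains $\ov\fn_H$. Let $y\in\fn\cap L_H$ and put $\beta=\exp(y)-1$. Then $p^ey\in\Lambda(U)$ and $\beta^{p^{c+e}}=\exp(p^cp^ey)-1$. Also $G_{c+l}\leq U\cap H^{p^{c+e+1}}$. Taking $t=a+1$ in Proposition \ref{Dich}(i) gives
\[F\beta^{(2a+1)p^{c+e}}\subseteq Y_n\fm_H^{(a+1)p^{c+e+1}}.\]
The exponent on the right is strictly larger than the one on the left. Since $F$ generates $Y_n$, a power of $y+pL_H$ kills the degree zero part of the $\fm_H$-adic graded module of $Y_n$. That part generates the graded module, so our assertion follows.

Next, we have
\[U\cap H=(C\cap H)G_n\leq\exp(\fc\cap L_H)\,H^{p^{n-b}},\]
so $Y_n$ is induced from the group on the right. Combining Lemma \ref{Induced} with the previous paragraph, we obtain the following statement.
\begin{enumerate}
\item[$(\ast)$] If $P$ is minimal in $\Ch_H(E)$ and lies in $\Ch_H(Y_n)$ for infinitely many $n$, then $P$ contains $\ov\fn_H$ and is generated by $P\cap\Sym(k\otimes\ov\fc_H)$.
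\end{enumerate}
The set $\Ch_H(E)$ has only finitely many primes of height $d-\delta$. They are minimal, and each $\Ch_H(Y_n)$ contains one of them. So $(\ast)$ applies to at least one of them. When $H=G$, it also applies to any $P$ as in (b).

It remains to check that $(\fn,\fc)$ is an $\fs$-pair. By \eqref{Lie}, we only need to show that $\fn\subseteq\fc$. A prime as in $(\ast)$ lies in the ideal generated by $\ov\fc_H$. Therefore $\ov\fn_H\subseteq\ov\fc_H$ for \emph{every} $H$.

Suppose that $y\in\fn\setminus\fc$. Choose a basis of $\fg$ that contains $y$ and a basis of $\fc$. For large $q$, the $\Zp$-span of $p^q$ times this basis is a powerful Lie sublattice of $L$. For the corresponding subgroup $H$, the class of $p^qy$ lies in $\ov\fn_H$ but not in $\ov\fc_H$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}\label{PfB}
(a) Let $P$ be minimal in $\Ch(J/I)$. The largest submodule of $J/I$ whose support omits $P$ is orbital, because an open subgroup of $\Gamma$ fixes $P$. Let $M$ be the quotient by this submodule. Then $M\neq0$, and $P$ is a minimal element of the support of every non-zero submodule of $M$.

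Let $E$ be the sum of the non-zero submodules of $M$ of least dimension. It is orbital and pure. Now apply Theorem \ref{Pair}(b) to $E$.

(b) Let $C=\exp(\fc\cap L)$ and $N=\exp(\fn\cap L)$. The group $C/N$ is free abelian pro-$p$. A choice of generators identifies $k[C/N]$ with the completion of $\Sym(k\otimes\ov\fc/\ov\fn)$. The image of $P\cap\Sym(k\otimes\ov\fc)$ generates an ideal of this completion; let $I_C$ be its preimage in $kC$. Then $\gr I_C=P\cap\Sym(k\otimes\ov\fc)$. The power series description in \S\ref{Unif} shows that $I_0:=I_CkG$ has $\gr I_0=P$.

Since $\fs\cdot\fc\subseteq\fn$, an open subgroup of $\Gamma$ stabilises $C$ and $N$ and acts trivially on $C/N$. So $I_0$ has only finitely many $\Gamma$-conjugates. Their intersection $I$ is $\Gamma$-invariant. The module $kG/I$ maps onto each $kG/\gamma(I_0)$ and embeds in their direct sum. Hence the minimal primes above $\gr I$ are exactly the $\Gamma$-conjugates of $P$. \qed

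\subsection{Proof of Theorem \ref{ThmA}}\label{PfA}
Let $G$ now be any compact $p$-adic analytic group. It has an open characteristic uniform subgroup $H$, by \cite[Corollaries 4.3 and 8.34]{DDMS}. As a $kH$-module, $kG/I$ is a finite sum of $G$-translates of $kH/(I\cap kH)$. So these two modules have the same grade. Conversely, a $\Gamma$-invariant right ideal of $kH$ generates a $\Gamma$-invariant right ideal of $kG$ of the same height. We may therefore assume that $G$ is uniform.

Suppose that $j(kG/I)>0$, and choose $P\in\Ch(kG/I)$ of height $j(kG/I)$. By Theorem \ref{ThmB}(a), $P$ is of type $(\fn,\fc)$ for some $\fs$-pair, and $\fc\neq0$ by \eqref{Heights}. If $\fn\neq0$, then $\fn$ is an $\fs$-stable subalgebra, so $\hgt P\geq\dim\fn\geq\mu$. If $\fn=0$, then $\fs$ kills $\fc$. In that case any line in $\fc$ is an $\fs$-stable subalgebra, so $\mu=1\leq\hgt P$.

Finally, let $\fn$ be an $\fs$-stable subalgebra of dimension $\mu$. Theorem \ref{ThmB}(b), applied to the pair $(\fn,\fn)$ and the prime generated by $\ov\fn$, gives an invariant right ideal of height $\mu$. \qed

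\section{Applications}\label{Appl}

\subsection{Complete lists of components and heights}\label{Lists}
\begin{cor}
Let $G$ be uniform.
\begin{enumerate}[{(}a{)}]
\item Suppose that the $\fs$-module $\fg$ has no trivial composition factor. Then the primes that are minimal above $\gr I$, for some $\Gamma$-invariant right ideal $I$, are exactly the ideals generated by $\ov\fn$, as $\fn$ runs over the $\fs$-stable subalgebras of $\fg$. The heights of proper invariant right ideals are exactly the dimensions of these subalgebras.
\item Suppose that the generalised null space $\fg_0$ of some $x\in\fs$ is abelian. Then the primes that occur are exactly those of type $(\fn,\fc)$ for some $\fs$-pair. The heights that occur are exactly the integers in the intervals $[\dim\fn,\dim\fc]$.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), every $\fs$-pair has $\fn=\fc$. In (b), the Fitting decomposition gives $\fc=x\cdot\fc+(\fc\cap\fg_0)$, so $\fc/\fn$ is abelian. Now apply both parts of Theorem \ref{ThmB}.
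\end{proof}

Part (b) applies, for example, when $\fg$ is reductive and $\Gamma$ contains conjugation by an open subgroup of a maximal torus.

Part (a) accounts for the table in \S\ref{Table}. If $\fg$ is simple and $\Gamma=G$, then the only stable subalgebras are $0$ and $\fg$. In the other three columns, $\fg=\fs\oplus\mathfrak p$ is a sum of two non-isomorphic, non-trivial irreducible $\fs$-modules, with $\dim\mathfrak p=n$, $16$ and $26$ respectively. As $0\neq[\mathfrak p,\mathfrak p]\subseteq\fs$, the summand $\mathfrak p$ is not a subalgebra. So the heights that occur are exactly $0$, $\dim\fs$ and $\dim\fg$.

\subsection{Linear actions}\label{Linear}
A right ideal $I$ is \emph{faithful} if $(1+I)\cap G=1$. It is \emph{controlled} by a closed subgroup $C$ if $I=(I\cap kC)kG$. By \cite[Theorem A]{A1}, there is a smallest closed subgroup that controls $I$, called its controller subgroup.

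\begin{thm}
Let $G$ be a free abelian pro-$p$ group of finite rank, and let $I$ be a faithful $\Gamma$-invariant prime ideal of $kG$. Then $I$ is controlled by the subgroup of elements of $G$ with finite $\Gamma$-orbit.
\end{thm}
\begin{proof}
The controller subgroup $C$ of $I$ is $\Gamma$-stable. The ideal $I\cap kC$ is faithful, invariant and prime, and no proper subgroup of $C$ controls it. So we may assume that $C=G$, and we must show that $\fs=0$.

Use \S\ref{Cocycle} with $U=G$, and put $M=kG/I$. This is a finitely generated torsion-free module over the commutative domain $R=kK/(I\cap kK)$. So $M$ embeds in a free $R$-module of finite rank, and each of its non-zero submodules contains a copy of $R$. By Lemma \ref{Sigma}(a), all these submodules have the same set $\sigma$.

Suppose that $W\in\sigma(M)$. Choose $i$, and $f$ vanishing on $W$, such that $\phi=f\circ\ov\xi_i$ is non-zero. Since $G$ is abelian, $\phi:G\to\Fp$ is a homomorphism. Theorem \ref{Control} gives $\phi I\subseteq I$. So $I$ is the sum of its intersections with the eigenspaces of $\phi$, and hence is controlled by $\ker\phi$. This is a contradiction.

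Thus $\sigma(M)=\emptyset$. By Lemma \ref{Sigma}(b) and Nakayama's Lemma, a power of $\omega$ kills $M$. As $I$ is prime and faithful, $D=1$. Then $\Lambda(G)=0$, and $\fs=0$ by \eqref{Lie}.
\end{proof}

If $p$ is odd and $\Gamma$ acts trivially on $G/G^p$, then each $\gamma\in\Gamma$ acts as the exponential of an element of $\fs$. So elements with finite orbit are fixed. The theorem therefore proves the conjecture in \cite[\S5.1]{AW}, which is modelled on Roseblade's \cite[Theorem D]{R}.

For right ideals in non-abelian groups, the corresponding statement is false. It fails even when $kG/I$ is \emph{critical}, meaning that all its proper quotients have smaller dimension.

\begin{example}
Let $G=\langle g\rangle\ltimes\langle u,z\rangle$ be the uniform Heisenberg group in which $z$ is central and $g^{-1}ug=uz^{p^2}$. Let $\lambda\in\Gamma=1+p^2\Zp$ fix $g$ and raise $u$ and $z$ to the power $\lambda$. Put $N=\langle u\rangle$. The permutation module $kG/(u-1)kG$ on $N\backslash G$ has graded module a polynomial ring in two variables. So it is critical and pure of dimension $2$.

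The vector $v=Ng-N$ is $\Gamma$-fixed. Its annihilator $I$ is therefore a non-zero invariant right ideal, and $kG/I$ is critical. If $h\in G$ fixes $v$, then $h^2\in N\cap g^{-1}Ng=1$, so $I$ is faithful. The elements with finite $\Gamma$-orbit form the subgroup $\langle g\rangle$, and $I\cap k\langle g\rangle=0$. Hence this subgroup does not control $I$.
\end{example}

\subsection{Permutation modules}\label{Perm}
A module is \emph{just infinite} if it is infinite dimensional over $k$ while all its proper quotients are finite dimensional. Ardakov \cite[Theorem D]{A2} proved the following for maximal parabolic subalgebras of $\mathfrak{sl}_n$.

\begin{cor}
Let $G$ be uniform, let $\fh$ be a proper Lie subalgebra of $\fg$, and let $\Gamma=\exp(\fh\cap L)$. Then $M=kG/(\Gamma-1)kG$ is just infinite if and only if $\fh$ is a maximal subalgebra.
\end{cor}
\begin{proof}
An intermediate subalgebra gives an infinite dimensional proper quotient. Conversely, suppose that $\fh$ is maximal. Let $E$ be a non-zero proper quotient of $M$, of dimension $\delta$; we must show that $\delta=0$. We may assume that $E$ is pure. As $\gr M=B/\ov\fh B$ is a domain, $\delta<d-\dim\fh$.

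Every right ideal containing $\Gamma-1$ is invariant under conjugation by $\Gamma$. So Theorem \ref{Pair} gives a pair $(\fn,\fc)$ with $[\fh,\fc]\subseteq\fn$ and $\dim\fc\geq d-\delta>\dim\fh$. The subalgebra $\fh+\fc$ must then equal $\fg$, so $\fn$ is an ideal of $\fg$. If $\fn\subseteq\fh$, then $\fh$ is also an ideal. Being maximal, it has codimension one, and so $\delta=0$.

Otherwise $\fn+\fh=\fg$. For large $a$, and then large $b$, the lattice
\[L_H=p^b\big(L+p^{-a}(\fn\cap L)\big)\]
defines an open normal uniform subgroup $H$ of $G$, and $L_H=(L_H\cap\fn)+(L_H\cap\fh)$. Conjugating, we see that $\ov\fn_H$ and $\ov{\fh^g}_H$ span $L_H/pL_H$ for each $g\in G$.

Over $kH$, the module $M$ is a finite direct sum of permutation modules with stabilisers $\Gamma^g\cap H$. So every prime in $\Ch_H(E)$ contains some $\ov{\fh^g}_H$. The prime of height $d-\delta$ given by Theorem \ref{Pair}(a) also contains $\ov\fn_H$, and is therefore maximal. Hence $\delta=0$.
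\end{proof}

\end{document}
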